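\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\p{\partial}
\def\e{\epsilon}
\def\O{\Omega}
\def\L{\Lambda}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\sm{\setminus}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\supp{\operatorname{supp}}

\begin{document}

\title{\bf The Levi-flat Plateau problem for smooth submanifolds of strongly pseudoconvex boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The question studied in this paper is when a compact real submanifold $M$ of codimension two, in a complex manifold of dimension $n+1$, bounds a Levi-flat hypersurface. This is the Levi-flat Plateau problem. We answer it for $n\ge3$ when $M$ is smooth (which always means $C^\infty$) and lies in a strongly pseudoconvex boundary. Nothing is assumed about the complex tangents of $M$, its topology, or the dynamics of its CR orbits.

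We first recall some terminology. For such an $M$, the complex tangent space $T^c_pM$ has complex dimension $n-1$ or $n$. In the first case $p$ is a CR point, and in the second it is a CR singular point. A CR point is {\it non-minimal} if it lies on a CR submanifold of $M$ of smaller dimension and the same CR dimension. If $M$ bounds a Levi-flat hypersurface, the leaves cut out such submanifolds. So non-minimality is a necessary condition, as was observed by Dolbeault-Tomassini-Zaitsev \cite{DTZ1} and Lebl \cite{Leb}.

For $n=1$ this condition is empty. The local theory in that case goes back to Bishop \cite{Bis}, Kenig-Webster \cite{KW1}, Moser-Webster \cite{MW} and Huang-Krantz \cite{HK}. The filling of spheres goes back to Bedford-Gaveau \cite{BG} and Bedford-Klingenberg \cite{BK}.

For $n\ge2$, Huang-Yin \cite{HY} and Fang-Huang \cite{FH} showed that non-minimality is locally sufficient near a real analytic non-degenerate CR singular point with an elliptic direction. The global problem was taken up in \cite{DTZ1,DTZ2} for manifolds whose CR singular points are elliptic. Dolbeault \cite{Dol} allowed some special hyperbolic points. Lebl-Noell-Ravisankar \cite{LNR2} treated real analytic CR images of hypersurfaces of $\C^n\times\R$. The closest earlier result is due to Fang-Huang-Yin-Zhou \cite{FHYZ}. They proved that a smooth non-minimal $M$ in a strongly pseudoconvex boundary bounds a smooth Levi-flat hypersurface if it has exactly two CR singular points, both elliptic.

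In these global results the CR orbits are cut out by the level sets of a function on $M$. One can then fill compact orbits one at a time, as in the theorem of Harvey-Lawson \cite{HL}. The general situation is different, as two submanifolds of the unit sphere $S^{2n+1}\subset\C^{n+1}$ show.

\begin{example}\label{ex}
(1) Let $\alpha>0$ be irrational and let $c>0$ be small. Then $M=\{|x_1||x_2|^\alpha=c\}\cap S^{2n+1}$ is non-minimal and has no CR singular points. Every CR orbit is dense in $M$.

(2) The manifold $M=\{\im\sum x_j^2=0\}\cap S^{2n+1}$ is non-minimal at its CR points. Its CR singular points form two $n$-spheres. It bounds a piece of the Levi-flat cone $\{\im\sum x_j^2=0\}$, which is singular at $0$.
\end{example}

Thus both non-closed leaves and singular points must be allowed. The following class turns out to be the right one.

\begin{defn}\label{def}
A closed subset $H$ of a complex manifold is a {\it Levi-flat hypersurface with isolated singularities} if the following holds for every $p\in H$. There are a neighborhood $V$ of $p$, an open interval $I\ni0$, and a smooth function $f(x,t)$ on $V\times I$, holomorphic in $x$, such that

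(a) $f(p,0)=0$ and $\re\p_tf\ge1/2$;

(b) $d_xf(x,t)\ne0$ whenever $f(x,t)=0$ and $(x,t)\ne(p,0)$;

(c) $H\cap V=\bigcup_{t\in I}P_t$, where $P_t=\{x\in V:f(x,t)=0\}$.
\end{defn}

Outside a discrete set, such an $H$ is an embedded smooth Levi-flat hypersurface. The model of a singular point is $f=t-g(x)$ and $H=\{\im g=0\}$, where $g$ is holomorphic with an isolated critical point. Our main result is the following.

\begin{thm}\label{main}
Let $\O$ be a Stein domain in a complex manifold of dimension $n+1$, with $n\ge3$. Let $M\subset\p\O$ be a compact smooth submanifold of real dimension $2n$, without boundary. Assume that $\O$ has smooth strongly pseudoconvex boundary near $M$. Then $M$ is non-minimal at all its CR points if and only if there is a compact set $\wh M$, with $M\subset\wh M\subset\O\cup M$, such that

{\rm(i)} near $M$, the set $\wh M$ is a smooth hypersurface with boundary $M$;

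{\rm(ii)} $\wh M\cap\O$ is a Levi-flat hypersurface with isolated singularities.

\noindent In this case $\wh M$ is unique and has finitely many singular points. It lies in every Stein open set containing $M$, and $\O\sm\wh M$ is Stein.
\end{thm}

This is the Levi-flat counterpart of \cite[Theorem 10.4]{HL}, where a maximally complex submanifold of a strongly pseudoconvex boundary is filled by a variety with finitely many singular points. The main ingredient is a Hartogs theorem.

\begin{thm}\label{hartogs}
Let $X$ be a Stein manifold of dimension $n+1$, with $n\ge3$, and let $K\subset X$ be compact and holomorphically convex. Then every Levi-flat hypersurface with isolated singularities in $X\sm K$ is the restriction of a unique one in $X$. In particular this applies to every closed smooth Levi-flat hypersurface of $X\sm K$.
\end{thm}

For complex hypersurfaces, extension results of this kind are due to Rothstein \cite{Ro}. For real analytic Levi-flat hypersurfaces one can extend the Levi foliation holomorphically, as Lins Neto \cite{LN} does. Neither tool applies to a smooth hypersurface with non-closed leaves. The case $K=\{0\}\subset\C^{n+1}$ of Theorem \ref{hartogs} already contains Siu's theorem \cite{Siu} that $\C\mathbb P^n$, $n\ge3$, has no smooth Levi-flat hypersurface.

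We do not treat $n=2$. In that dimension either theorem would rule out smooth Levi-flat hypersurfaces in $\C\mathbb P^2$ (Remark \ref{proj}), a long-standing problem; see \cite{Sh}. Under their hypotheses, the authors of \cite{FHYZ} also prove that $\wh M$ has no singular points and equals the hull of holomorphy of $M$. We do not reprove these facts.

Here is the idea of the proof. For a leaf $L$, consider the map $(x,y)\mapsto x-y$ on $L\times L$. Its fibers have dimension at least $n-1\ge2$, which is enough for a Hartogs phenomenon for locally constant functions. We apply this to the function that records whether two nearby points lie on the same plaque. It follows that, in a small shell around a pseudoconcave boundary point, no leaf passes twice through the same foliation box (\S3). The leaves in the shell are then closed, and they extend together to a smooth family (\S4). The use of the diagonal is inspired by the connectedness theorems of Frankel \cite{Fra} and Fulton-Hansen \cite{FuH}; Ni-Wolfson \cite{NW} applied Lefschetz theory to real analytic Levi-flat manifolds.

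In \S5 we fill $M$ near each of its points. At a CR singular point we slice along an elliptic direction, as in \cite{HY} and \cite{Bur}, and use a theorem of Kenig-Webster and Huang. The formal flattening of \cite{HY} is replaced by Reeb's argument for foliations near a center \cite{Re}. Theorem \ref{main} is deduced in \S6.

\section{Some consequences of the maximum principle}

In this section $n\ge2$ and $U$ is a complex manifold of dimension $n+1$. In \S\S2--4, a Levi-flat hypersurface is always meant in the sense of Definition \ref{def}; it may be empty. We write psh for plurisubharmonic.

We call $(V,I,f)$ a {\it chart} and the $P_t$ its {\it plaques}. By (a), $|f(x,t)-f(x,t')|\ge|t-t'|/2$. So the plaques are disjoint, and the function $\tau:H\cap V\to I$ that equals $t$ on $P_t$ is continuous. Near a point where $d_xf\ne0$, the set $H$ is a smooth Levi-flat hypersurface and $\tau$ defines its Levi foliation. Such points are called {\it regular}. The other points of $H$ are {\it singular} and form a closed discrete set. A {\it box} is a chart at a regular point whose plaques are graphs over a fixed ball.

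A complex hypersurface in $H\cap V$ is tangent to the Levi foliation on a dense open subset, so $\tau$ is locally constant on it. Hence the open subsets of the plaques generate a topology on $H$ that does not depend on the charts. Its connected components are the {\it leaves}. Plaques are hypersurfaces of dimension $n\ge2$ with isolated singularities, so they are normal. Therefore the regular points of a leaf form one leaf of the Levi foliation in the usual sense. In particular, a leaf meets only countably many plaques of a chart.

\begin{lem}\label{chart}
Let $f(x,t)$ be smooth near $(0,0)\in\C^{n+1}\times\R$ and holomorphic in $x$, with $f(0,0)=0$ and $\p_tf(0,0)=1$. Suppose that $f(\cdot,0)$ and $d_xf(\cdot,0)$ have no common zero near $0$, except possibly $0$. Then {\rm(a)} and {\rm(b)} of Definition \ref{def} hold near $(0,0)$.
\end{lem}

\begin{proof}
Only (b) needs proof. The Taylor series of $f$ is a unit times $t-g(x)$, with $g\in\C[[x]]$. By hypothesis the ideal $(g,\p g)$ has finite codimension in $\C[[x]]$. So does $(\p g)$: otherwise $\p g$ would vanish on a non-constant formal arc, and $g$ would vanish on the same arc. Thus the ideal $(t-g,\p g)$ of $\C[[x,t]]$, which is generated by the Taylor series of $f$ and of the $\p_{x_j}f$, contains all monomials of some degree $k$. Hence a common zero of $f$ and $d_xf$ near $(0,0)$ satisfies $|(x,t)|^k\le C|(x,t)|^{k+1}$.
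\end{proof}

Call a closed set $E\subset U$ {\it ruled} if each of its points lies on a germ of a complex hypersurface contained in $E$. We use Bishop's compactness theorem \cite{Ch}: a sequence of complex hypersurfaces with locally bounded volumes has a subsequence that converges, as sets, to a complex hypersurface or to the empty set.

\begin{lem}\label{ruled}
Let $H,H'$ be Levi-flat hypersurfaces in $U$.

{\rm(1)} Let $Z$ be an irreducible complex hypersurface of $U$ or a leaf of $H'$. If $H$ contains a non-empty open subset of $Z$, then $Z\subset H$.

{\rm(2)} The closure of a union of leaves of $H$ is ruled.

{\rm(3)} The closure $E(H,H')$ of $(H\sm H')\cup(H'\sm H)$ is ruled.

{\rm(4)} Let $E$ be ruled and let $g:U\to\C^k$ be holomorphic, $0\le k\le n-1$. Then a strictly psh function has no local maximum on $E\cap g^{-1}(0)$.
\end{lem}

\begin{proof}
(1) The manifold points of $Z$ form a connected dense set $Z^*$. Let $q\in Z^*$ be a limit of points near which $Z\subset H$. Then $q\in H$. Take a chart at $q$ and a connected neighborhood $Z'\subset V$ of $q$ in $Z^*$. Some open piece of $Z'$ lies in a plaque $P_t$. So $f(\cdot,t)\equiv0$ on $Z'$, and $Z'\subset H$. The claim follows by connectedness.

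(2) Let points $q_j$ of the union tend to $p$, and take a chart at $p$. The irreducible components of the plaques through the $q_j$ lie in the union. They have locally bounded volumes, since $f(\cdot,\tau(q_j))\to f(\cdot,0)$. Apply Bishop's theorem.

(3) By (1), a leaf of $H$ that is not contained in $H'$ meets $H'$ in a nowhere dense subset. So $H\sm H'$ has the same closure as the union of these leaves. Apply (2).

(4) Each point of $E\cap g^{-1}(0)$ lies on an analytic germ of positive dimension in that set.
\end{proof}

\begin{lem}\label{corner}
Let $\psi_1,\psi_2$ be smooth and strictly psh on $U$, and let $\psi_2(p)=0$. If two Levi-flat hypersurfaces in $\{\psi_1>0\}$ agree on $\{\psi_1>0,\psi_2>0\}$, then they agree on $\{\psi_1>0\}\cap V$ for some neighborhood $V$ of $p$.
\end{lem}

\begin{proof}
The set $E$ of Lemma \ref{ruled}(3) is closed in $\{\psi_1>0\}$ and lies in $\{\psi_2\le0\}$. Work in local coordinates, and let $g_x$ be the Levi polynomial of $\psi_1$ at $x$. Choose $R,\e>0$ so that, for $x$ near $p$ and $|y-x|\le R$, we have $\psi_1(y)\ge\psi_1(x)+\re g_x(y)$, and $\psi_2(y)-\e|y-x|^2$ is strictly psh in $y$. If $x\in E$, then $E\cap\{g_x=0,\ |y-x|\le R\}$ is compact and contains $x$. By Lemma \ref{ruled}(4), $\psi_2(y)-\e|y-x|^2$ attains its maximum on this set where $|y-x|=R$. Hence $\psi_2(x)\le-\e R^2$, which is false for $x$ near $p$.
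\end{proof}

\section{Separation of leaves, Proof of Theorem \ref{hartogs}---Part I}

From now on $n\ge3$. The locally constant functions below take values in $\{0,1\}$.

\begin{lem}\label{conn}
Let $\psi_0\le\psi_1$ be smooth real functions on a complex manifold $\Sigma$, and suppose that $T=\supp(\psi_1-\psi_0)\cap\{\psi_1\ge0\}$ is compact. Suppose that at each point of $T$ there is a complex $2$-plane on which both Levi forms are positive definite. Then every locally constant function $\chi$ on $\{\psi_0>0\}$ extends to a locally constant function on $\{\psi_1>0\}$.
\end{lem}

\begin{proof}
Put $\psi_s=(1-s)\psi_0+s\psi_1$ and $W_s=\{\psi_s>0\}$. Then $W_s\sm W_0\subset T$. Every component of $W_s$ meets $W_0$, since otherwise $\psi_s$ would have a local maximum at a point of $T$. So an extension of $\chi$ to $W_s$ is unique, and the set of $s\in[0,1]$ for which it exists is a closed interval containing $0$. Let $s<1$ belong to this interval, and put $T_s=T\cap\{\psi_s=0\}$.

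Each $q\in T_s$ has arbitrarily small neighborhoods whose intersection with $W_s$ is non-empty and connected. This is clear if $d\psi_s(q)\ne0$. Otherwise the real Hessian of $\psi_s$ at $q$ has at least two positive eigenvalues, because every real hyperplane in a complex $2$-plane contains a complex line. By the Morse lemma with parameters, $\psi_s=|\xi|^2+g(\zeta)$ in suitable coordinates, with $\xi\in\R^2$ and $g(0)=0$. Take $\{|\xi|<\e,|\zeta|<\e'\}$, with $\e'$ so small that $|g|<\e^2/4$. Every point of $W_s$ in this neighborhood is joined radially in $\xi$ to the connected set $\{|\xi|=3\e/4\}\subset W_s$.

It follows that $\chi$ extends to a locally constant function on $W_s\cup T_s$. Two disjoint relatively open subsets of a subspace of a metric space lie in disjoint open sets. So $\chi$ extends further to an open neighborhood of $W_s\cup T_s$. Since $T$ is compact, this neighborhood contains $W_{s'}$ for some $s'>s$.
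\end{proof}

The next lemma concerns a leaf that need not be closed. We say that a function $\psi(x,y)$ on an open subset of $\C^{n+1}\times\C^{n+1}$ is {\it diagonally strictly psh} if its Levi form is positive on all vectors $(\xi,\xi)$ with $\xi\ne0$.

\begin{lem}\label{pairs}
Let $H$ be a Levi-flat hypersurface in $U\subset\C^{n+1}$, and let $L$ be a leaf without singular points. Let $\psi_0\le\psi_1$ be smooth and diagonally strictly psh on an open set $\mathcal U\subset U\times U$. Suppose that $T=\supp(\psi_1-\psi_0)\cap\{\psi_1\ge0\}$ is compact. Give $L$ its leaf topology. Then every locally constant function on $(L\times L)\cap\{\psi_0>0\}$ extends to one on $(L\times L)\cap\{\psi_1>0\}$.
\end{lem}

\begin{proof}
Cover $T$ by finitely many open sets $\mathcal V_j\subset\mathcal U$, each disjoint from $H\times H$ or contained in a product of two chart domains. Choose $\theta_j\in C_c^\infty(\mathcal V_j)$ with $\theta_j\ge0$, $\sum\theta_j\le1$, and $\sum\theta_j=1$ near $T$. Starting from $\psi_0$, add the functions $\theta_j(\psi_1-\psi_0)/N$ one at a time, running through all $j$ in each of $N$ rounds. The last function obtained is positive exactly where $\psi_1$ is. On $T$, every intermediate function is within $O(1/N)$ in $C^2$ of a convex combination of $\psi_0$ and $\psi_1$. So for large $N$ they are all diagonally strictly psh on $T$.

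Consider one step $\psi\le\psi'$, with $\psi'-\psi$ supported in $\mathcal V_j$. The space $(L\times L)\cap\mathcal V_j$ is the topological sum of manifolds $\Sigma=(P\times P')\cap\mathcal V_j$, where $P,P'$ are components of plaques. Each $\Sigma$ is closed in $\mathcal V_j$. So $\Sigma\cap\supp(\psi'-\psi)\cap\{\psi'\ge0\}$ is a compact subset of $T$. At $(x,y)\in\Sigma$, the vectors $(\xi,\xi)$ with $\xi\in T_xL\cap T_yL$ are tangent to $\Sigma$, and
$$\dim_\C(T_xL\cap T_yL)\ge n-1\ge2.$$
Thus Lemma \ref{conn} applies on each $\Sigma$. Outside $\supp\theta_j$ nothing changes, so the extensions fit together.
\end{proof}

We now fix the local model. Write $x=(z,w)\in\C^n\times\C$ and $h(x)=\re w$. For a constant $0<c\le1$ put
\begin{equation}\label{model}
\phi(x)=h(x)+c|x|^2,\qquad U=\{|x|<3,\ \phi>0\}.
\end{equation}

\begin{prop}\label{sep}
Let $H$ be a Levi-flat hypersurface in the set $U$ of \eqref{model}. There is $\delta>0$ with the following property. For $0<r<\delta/4$ let
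$$G_r=\{r<|x|<\delta/4,\ h(x)>-cr^4/40\}\subset U.$$
Then every regular point of $H\cap G_r$ has a box in which no two plaques belong to the same leaf of $H\cap G_r$.
\end{prop}

\begin{proof}
{\bf Step I: A function of pairs.} Let $A=\{|x|\le2,\ \phi\ge c/4\}$, a compact subset of $U$. Cover $H\cap A$ by finitely many compact sets $A_j\subset H$, each inside a chart $V_j$ with function $\tau_j$. We arrange that each singular point lies in at most one $A_j$. Near a point of $A_j\cap A_k$, the function $\tau_k$ is then an injective function of $\tau_j$. By compactness there is $0<\delta<1/4$ such that
$$\chi(x,y)=\begin{cases}1&\text{if }\tau_j(x)=\tau_j(y),\\0&\text{otherwise,}\end{cases}\qquad x\in A_j,\ y\in H,\ |x-y|<\delta,$$
is well defined and independent of $j$. The function $\chi$ is locally constant for the product of the leaf topologies.

\medskip
{\bf Step II: Two barriers.} Fix $r$, and put $\eta=cr^4/40$ and $\e=\eta/6$. On $\{|x|<7/4,\ |x-y|<\delta\}$ define
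\begin{gather*}
m=\tfrac12\big(h(x)+h(y)\big)-\tfrac12\sqrt{h(x-y)^2+\e^2},\\
u_0=\tfrac c2(|x|^2-1),\qquad u_1=\tfrac c{20}|x|^2|y|^2+\e(|x|^2-5).
\end{gather*}
Then $0\le\min(h(x),h(y))-m\le\e/2$. Let $\kappa$ be a smooth convex function with $\kappa(s)=\max(s,0)$ for $|s|\ge\e$ and $0\le\kappa(s)-\max(s,0)\le\e/2$ for all $s$. Let $0\le\beta\le1$ be smooth, compactly supported in $\{|v|<\delta\}$, and equal to $1$ for $|v|\le\delta/2$. Put
$$\psi_0=m+u_0,\qquad\psi_1=\psi_0+\beta(x-y)\,\kappa(u_1-u_0).$$
In the directions $(\xi,\xi)$, the function $m$ is affine and $\beta(x-y)$ is constant. Also $|x|^2|y|^2=|x\otimes y|^2$ is psh, and $0\le\beta\kappa'\le1$. So $\psi_0\le\psi_1$ are diagonally strictly psh.

We need three estimates. First, since $|x|,|y|<2$ and $|x|^2\le2|y|^2+2\delta^2$, we have
$$u_0\le c\min(|x|^2,|y|^2)-\tfrac c4,\qquad u_1\le\tfrac c5\min(|x|^2,|y|^2)-\e.$$
Therefore
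\begin{equation}\label{inside}
\min(\phi(x),\phi(y))\ge\max\big(\psi_0+c/4,\ \psi_1+\e/2\big).
\end{equation}
Second, if $|x|\ge3/2$, then $u_0\ge\frac{5c}{18}|x|^2\ge u_1+\e$. So
\begin{equation}\label{outer}
\psi_1=\psi_0\quad\text{for }|x|\ge3/2.
\end{equation}
Third, on $G_r\times G_r$ we have $\beta=1$, so
\begin{equation}\label{shell}
\psi_1\ge m+u_1>(-\eta-\e/2)+(2\eta-5\e)>0\quad\text{on }G_r\times G_r.
\end{equation}
By \eqref{inside}, $\{\psi_0>0\}\subset A\times A$. By \eqref{inside} and \eqref{outer}, the set $T$ of Lemma \ref{pairs} is a compact subset of $U\times U$. Hence, for each leaf $L$ of $H$ without singular points, the restriction of $\chi$ to $(L\times L)\cap\{\psi_0>0\}$ extends to a locally constant function $\chi_L$ on $(L\times L)\cap\{\psi_1>0\}$.

\medskip
{\bf Step III: The values of $\chi_L$ near the diagonal.} Let $q\in H\cap G_r$ be regular. The function $\psi(x)=\psi_1(x,x)$ is strictly psh, and $q\in W=\{\psi>0\}\subset U$. The leaf of $H\cap W$ through $q$ contains a point with $\psi_0(x,x)>0$. Otherwise it would lie in $\{|x|\le3/2\}$ by \eqref{outer}, and $\psi$ would attain a maximum on its closure in $W$, contrary to Lemma \ref{ruled}. So there is a path $\alpha$ of regular points in this leaf with $\alpha(0)=q$ and $\psi_0(\alpha(1),\alpha(1))>0$.

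Choose a box $V\subset G_r$ at $q$ so small that $\alpha$ lifts by holonomy to a nearby path $\alpha_x$, in the leaf of $x$, for every $x\in H\cap V$. For small $V$ and $x,y\in H\cap V$, the path $(\alpha_x,\alpha_y)$ stays in $\{\psi_1>0\}$ and ends in $\{\psi_0>0\}$. Holonomy is injective, so $\chi(\alpha_x(1),\alpha_y(1))=1$ exactly when $x$ and $y$ lie on the same plaque of $V$. Thus, for $x,y\in L\cap V$,
\begin{equation}\label{value}
\chi_L(x,y)=1\iff x,y\text{ lie on the same plaque of }V.
\end{equation}

Suppose now that points $x,y$ on different plaques of $V$ are joined by a path $\gamma$ in a leaf of $H\cap G_r$. We may assume that $\gamma$ consists of regular points. Its lifts to nearby leaves have the same properties. Only countably many leaves of $H$ contain singular points, and they meet only countably many plaques of $V$. So we may assume that $\gamma$ lies in a leaf $L$ of $H$ without singular points. By \eqref{shell}, $\chi_L$ is defined and constant along the path $(x,\gamma(s))$. Hence $\chi_L(x,x)=\chi_L(x,y)$, which contradicts \eqref{value}.
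\end{proof}

\section{Proof of Theorem \ref{hartogs}---Part II}

\begin{prop}\label{local}
Let $H$ be a Levi-flat hypersurface in the set $U$ of \eqref{model}. Then there is a Levi-flat hypersurface $H'$ in a neighborhood $V$ of $0$ with $H'\cap U=H\cap V$.
\end{prop}

\begin{proof}
Let $D=\{\phi\le0\}$, a closed ball, and let $\|z\|=\max|z_j|$. Since the singular points are discrete in $U$, we can choose $0<r<r'$ and $\eta'>0$ so that
$$G=\{r<\|z\|<r',\ |w|<\eta'\}$$
lies in $G_r$ and contains no singular point. Put $\wh G=\{\|z\|<r',\ |w|<\eta'\}$.

\medskip
{\bf Step I: Extension of the leaves.} By Proposition \ref{sep}, the leaves $\L$ of $H\cap G$ are closed submanifolds of $G$, and their volumes are locally uniformly bounded. As $n\ge3$, we have $H^1(G,\mathcal O)=0$ by Frenkel's lemma \cite{Fre}. Also $H^2(G,\mathbb Z)=0$. So $\L$ is the divisor of a holomorphic function, which extends to $\wh G$ by Hartogs' theorem. Let $\wh\L$ be the zero set of the extension.

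An analytic subset of $\wh G$ of dimension at least $2$ meets $G$, since otherwise it would have a compact slice $w=\mathrm{const}$ of positive dimension. Hence each $\wh\L$ is irreducible. Also, different $\wh\L$ are disjoint, since their intersection would have dimension $n-1\ge2$. (A similar count appears in \cite{DTZ2}.)

The volumes of the $\wh\L$ are locally uniformly bounded in $\wh G$. To see this, put $\omega_1=dd^c|z|^2$ and $\omega_2=dd^c|w|^2$. Let $u(z)$ have compact support in $\{\|z\|<r'\}$ and equal $|z|^2$ near $\{\|z\|\le r\}$. For any cut-off function $\kappa(w)\ge0$, Stokes' theorem gives
$$\int_{\wh\L}\kappa\,dd^cu\wedge\omega_1^{n-2}\wedge\omega_2=0,\qquad
\int_{\wh\L}\kappa\,dd^cu\wedge\omega_1^{n-1}=\int_{\wh\L}u\,dd^c\kappa\wedge\omega_1^{n-1}.$$
Together with the bound in $G$, the first identity bounds the mass of $\omega_1^{n-1}\wedge\omega_2$ on compact subsets of $\wh G$. The second then bounds the mass of $\omega_1^n$.

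\medskip
{\bf Step II: The sets $\wh\L\sm D$ are exactly the leaves of $H\cap\wh G$.} A non-empty ruled subset $E$ of $\wh G\sm D$ meets $G$. Indeed, through a point of $E$ there is a complex hyperplane missing $D$. If $E\cap G=\emptyset$, then cutting $E$ by this hyperplane and by $w=\mathrm{const}$ gives a non-empty compact set. This contradicts Lemma \ref{ruled}(4), as $2\le n-1$.

So each irreducible component of $\wh\L\sm D$ meets $G$, and hence contains $\L$. Thus $\wh\L\sm D$ is irreducible. By Lemma \ref{ruled}(1) it lies in $H$, and so in a single leaf of $H\cap\wh G$. Conversely, any leaf of $H\cap\wh G$ meets $G$, because its closure is ruled. It therefore contains some $\L$, and it lies in $\wh\L$ by the identity theorem.

\medskip
{\bf Step III: The leaves near $0$.} Put $\wh H=\bigcup\wh\L$, so that $\wh H\sm D=H\cap\wh G$. By Bishop's theorem, any sequence $\wh\L_k$ with a limit point $q\in\wh G$ has a subsequence converging to a hypersurface $Z\ni q$. Each irreducible component of $Z$ meets $G$, and $Z\cap G\subset H$. So each component is one of the $\wh\L$. In particular $\wh H$ is closed. If $0\notin\wh H$, we take $H'=\emptyset$.

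Otherwise $0\in\wh\L_0$ for exactly one leaf $\L_0$. Take a box $V_0\subset G$ as in Proposition \ref{sep} at a point of $\L_0$, with plaques $P_t$, $t\in I$. Let $\L_t$ be the leaf containing $P_t$, so that $\wh\L_t\cap V_0=P_t$. We have the following three facts.

(A) {\it For every open interval $I'$ with $0\in I'\subset I$, each $\wh\L$ passing close enough to $0$ is $\wh\L_t$ for some $t\in I'$.} Otherwise there would be a limit $Z\ni0$ of hypersurfaces $\wh\L_k$ missing $\bigcup_{t\in I'}P_t$. This is impossible, as $Z\supset\wh\L_0\supset P_0$. Fix a neighborhood $V_1$ of $0$ for which (A) holds with $I'=I$.

(B) {\it If $t_k\to t\in I$, then all limit points of $\wh\L_{t_k}$ in $V_1$ lie on $\wh\L_t$.} Such a point lies on a component of a limit $Z$. By (A) this component is some $\wh\L_{t'}$. Since $Z\cap V_0\subset P_t$, we get $t'=t$.

(C) {\it Each regular point of $H$ on $\wh\L_0\sm D$ has a box whose plaque with parameter $t$ is the intersection of the box with $\wh\L_t$.} By Step II, we can join the point to $P_0$ by a path of regular points in the leaf $\wh\L_0\sm D$. Reparametrize a box at the point by the holonomy of this path, which is a smooth diffeomorphism. Then the plaque with parameter $t$ lies in $\wh\L_t$. The $\wh\L_t$ are disjoint and lie in $H$ outside $D$, which gives (C).

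\medskip
{\bf Step IV: Construction of a chart.} The germ of $\wh\L_0$ at $0$ contains only finitely many of the hypersurfaces $w=\e z_1^2$. Those with $|\e|<c$ meet $D$ only at $0$. After a change of coordinates we may thus assume that $\{w=0\}\cap D=\{0\}$ and that $\wh\L_0$ does not contain the $z_1$-axis near $0$. Choose a polydisc $\{|z_1|<\e_1\}\times\Delta\Subset V_1$ such that $\wh\L_0$ misses $\{|z_1|=\e_1\}\times\overline\Delta$. By (B) the same is true of $\wh\L_t$ for small $t$. So in this polydisc $\wh\L_t$ is the divisor of a reduced monic polynomial $f(\cdot,t)$ in $z_1$, with coefficients holomorphic on $\Delta$.

Choose a small $\e_2>0$ such that the compact set
$$\{|z_1|\le\e_1,\ |z_2|=\e_2,\ z_3=\dots=z_n=w=0\}\subset U$$
contains no singular point of $H$. By (B), (C) and the residue formula, the power sums of the roots of $f$ are smooth in $(z_2,\dots,z_n,w,t)$ near the circle $\{|z_2|=\e_2,\ z_3=\dots=z_n=w=t=0\}$. So the degree of $f$ is constant for small $t$, and its coefficients are smooth near that circle. Cauchy's formula in $z_2$ now shows that $f$ is smooth near $(0,0)$.

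Let $q\in\wh\L_0\sm D$ be a regular point of $H$ near $0$. Then $d_xf(q,0)\ne0$, since $f(\cdot,0)$ is reduced. By (C) there is a smooth curve $q(t)\in\wh\L_t$ with $q(0)=q$, transversal to $\wh\L_0$. Differentiating $f(q(t),t)=0$ gives $\p_tf(q,0)\ne0$. Hence the analytic sets
$$\{f(\cdot,0)=0,\ d_xf(\cdot,0)=0\},\qquad\{f(\cdot,0)=0,\ \p_tf(\cdot,0)=0\}$$
have only countably many points outside $D$. Since $\phi$ is strictly psh, an analytic germ of positive dimension at $0$ has uncountably many points with $\phi>0$. So both sets have dimension at most $0$ at the origin. The second is defined by two equations, so it does not contain the origin.

Thus Lemma \ref{chart} applies to $f/\p_tf(0,0)$. Together with (A), it gives a chart for $\wh H$ at $0$. We take $H'$ to be the restriction of $\wh H$ to this chart.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hartogs}]
If two Levi-flat hypersurfaces in $X$ agree outside a compact set, they coincide by Lemma \ref{ruled}(3) and (4). This gives uniqueness. The set $K$ is an intersection of sets $\{\rho\le0\}$, where $\rho$ is a smooth strictly psh exhaustion of $X$ \cite[Theorem 5.1.6]{Ho}. By uniqueness it is enough to treat $K=\{\rho\le0\}$.

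By Forstneri\v c's theorem \cite{For}, $X$ has a holomorphic function $g$ without critical points. For small $\e>0$, the strictly psh function $\sigma=\re g+\e\rho$ has no critical point on $K$. Put $K_s=K\cap\{\sigma\le s\}$, and let $H$ be the given hypersurface. An extension of $H$ to $X\sm K_s$ is unique. Indeed, for two different extensions, $\sigma$ would attain a maximum on the ruled set of Lemma \ref{ruled}(3). So the set of $s$ for which the extension exists is closed, and it contains all large $s$. Since $K_s$ is empty for very negative $s$, it remains to show that this set is open.

Suppose that $H$ has been extended to $X\sm K_s$, and let $p\in T=K\cap\{\sigma=s\}$. After a quadratic change of coordinates at $p$ and a dilation, the set $U$ of \eqref{model} lies in $\{\sigma>s\}$, for some $c$. Proposition \ref{local} gives a hypersurface $H_p$ near $p$ that agrees with $H$ where $\phi>0$. We apply Lemma \ref{corner} three times.

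With $(\psi_1,\psi_2)=(\sigma-s,\phi)$, it shows that $H_p=H$ near $p$ on $\{\sigma>s\}$. With $(\psi_1,\psi_2)=(\rho,\sigma-s)$, it then shows that $H_p=H$ near $p$ on $\{\rho>0\}$. So, after shrinking its domain, $H_p$ agrees with $H$ outside $K_s$. Finally, with $\psi_1$ positive and $\psi_2=\sigma-s$, it shows that $H_p=H_{p'}$ near each point of $T$ where both are defined.

Since $T$ is compact, the $H_p$ glue to a Levi-flat hypersurface in a neighborhood $W$ of $T$, which agrees with $H$ on $W\sm K_s$. The open set $W\cup(X\sm K_s)$ contains $X\sm K_{s'}$ for some $s'<s$.
\end{proof}

\section{Local filling near CR points and CR singular points}

Let $\O$ and $M$ be as in Theorem \ref{main}. Let $S$ be the set of CR singular points, and let $\rho$ be a strictly psh local defining function of $\O$. A {\it local filling} at $p\in M$ is a germ at $p$ of a smooth Levi-flat hypersurface with boundary $M$ whose interior lies in $\O$.

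Let $L$ be a non-vanishing local section of $T^{1,0}M$ over $M\sm S$. The real field $Y=i[L,\overline L]$ is tangent to $M$. By strong pseudoconvexity it is not in $T^c\p\O$. So $JY$ is transversal to $\p\O$, and $\mathcal D=T^cM\oplus\R Y$ has corank one in $TM$. Every CR submanifold of $M$ of CR dimension $n-1$ is tangent to $Y$. Hence non-minimality at all CR points is equivalent to the integrability of $\mathcal D$. In that case $\mathcal D$ does not depend on $L$, and its leaves are the CR orbits. The following lemma is classical; compare \cite{DTZ2}.

\begin{lem}\label{CR}
A local filling at a CR point $p$ exists if and only if $M$ is non-minimal at all points near $p$. It is then unique.
\end{lem}

\begin{proof}
If $H$ is a local filling, then $T^cH\cap TM$ is an integrable distribution of corank one containing $T^cM$. So it equals $\mathcal D$, and $M$ is non-minimal.

Conversely, let $t$ be a local first integral of $\mathcal D$ with $dt\ne0$, and let $O_t$ be its level sets. Choose coordinates $(z,w)$ at $p$ with $\mathcal D_p+J\mathcal D_p=\{w=0\}$. Then $(z,t)$ embeds $M$ near $p$ in $\C^n\times\R$. It maps $O_t$ onto a strongly pseudoconvex hypersurface $O'_t\subset\C^n$, on which $w$ is a CR function. By Lewy's theorem with a parameter (see \cite{HT,LNR1}), $w$ extends to the pseudoconvex sides as a function $g(z,t)$ that is holomorphic in $z$ and jointly smooth up to the boundary. We have $d_zg=0$ at $p$. Since $T_pM\ne\{w=0\}$, it follows that $\p_tg\ne0$ at $p$. So $(z,t)\mapsto(z,g(z,t))$ parametrizes a smooth Levi-flat hypersurface with boundary $M$. Its interior is swept out by small analytic discs attached to $M$, so $\rho<0$ there.

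The leaves of any local filling are graphs, over one side of $O'_t$, of holomorphic functions with boundary values $w$. The side is determined by $\O$, because $JY$ is transversal to $\p\O$. This gives uniqueness.
\end{proof}

At CR singular points we use the following result.

\begin{thm}[Kenig-Webster \cite{KW2}, Huang \cite{Hu}]\label{KWH}
Let $N\subset\C^k$ be a smooth real $k$-dimensional submanifold with an elliptic complex tangent at $p$. Then a neighborhood of $p$ in $N$ is the smooth boundary of a smooth $(k+1)$-dimensional submanifold $\wt N$. The interior of $\wt N$ is foliated by the interiors of mutually disjoint embedded closed analytic discs attached to $N$. These discs shrink to $p$ as they approach $p$.
\end{thm}

\begin{prop}\label{sing}
If $M$ is non-minimal at its CR points, then there is a unique local filling at every $p\in S$.
\end{prop}

\begin{proof}
Choose coordinates $(z,w)$ at $p=0$ with $\rho=-\re w+O(2)$. Then $M$ is a graph $w=F(z)$ with $F=O(|z|^2)$, and we use $z$ as a coordinate on $M$. We have $S=\{\bar\p F=0\}$, and $T^{1,0}M=\ker\p\bar F$ outside $S$. Let $A(z)$ and $B(z)$ be the Levi forms of $\re F$ and $\im F$. Near $0$, $A$ is positive definite.

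\medskip
{\bf Step I: A Lipschitz form defining the orbits.} Locally outside $S$, the distribution $\mathcal D$ is the kernel of
$$\theta=a\,\p\bar F+\bar a\,\bar\p F$$
for a smooth function $a\ne0$. Integrability implies $(\re a)B=(\im a)A$ on the hyperplane $T^{1,0}_zM$. So we may take $a=1+i\mu$, where $B=\mu A$ on that hyperplane. The hyperplane has dimension at least $2$. By the min-max principle, $\mu$ is therefore the second largest eigenvalue of $B$ relative to $A$. Hence $\mu$ extends to a Lipschitz function near $0$.

Let $\ell$ be the linear part of $z\mapsto\p\bar F(z)$. Its conjugate linear part has matrix $A(0)-iB(0)$, which is invertible. So the values of $\ell$ span $(\C^n)^*$ over $\C$. Letting $z\to0$ along rays, we see that $B(0)-\mu(0)A(0)$ vanishes on $n$ hyperplanes with independent conormals. Since $n\ge3$, it is zero. (This is a case of the quadratic flattening theorem of \cite{FH}.)

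Now divide $w$ by $a(0)$ and subtract a holomorphic quadratic polynomial in $z$. Then $F=Q+O(|z|^3)$, where $Q$ is a real quadratic form with positive definite Hermitian part. Up to a constant factor, $\theta$ keeps its form, with $a$ Lipschitz and $a(0)=1$. Consequently $\theta-dQ$ vanishes at $0$ and has Lipschitz constant $O(r)$ on $\{|z|<r\}$.

Since $Q(z)+Q(iz)>0$ for $z\ne0$, the form $Q$ has at least $n$ positive eigenvalues. In particular, $S$ lies near $0$ in a submanifold of real dimension at most $n$. The holomorphic part of $Q$ has a null vector $e_1\ne0$, and $Q$ is positive definite on $\C e_1$. As $n\ge3$, there is a vector $e_2$ that is $Q$-orthogonal to $\C e_1$ with $Q(e_2)>0$. After a linear change of $z$ we may thus write
$$z=(\xi,b),\qquad\xi=(z_1,\re z_2)\in\R^3,\qquad b=(\im z_2,z_3,\dots,z_n),$$
with $Q(\xi,0)=|\xi|^2$. We also put $z'=(z_2,\dots,z_n)$.

\medskip
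{\bf Step II: The orbits meet the slices $b=\mathrm{const}$ in convex spheres.} Let $\Theta_b(\xi)$ be the vector field dual to the restriction of $\theta$ to such a slice. Near $0$, the map $\Theta_b(\xi)-2\xi$ has Lipschitz constant at most $1/10$. So $\Theta_b$ has a unique zero $\xi_b$, and $\xi_b\to0$ as $b\to0$. All other points of the slice are CR points, where $\theta$ is smooth and integrable.

In polar coordinates $\xi=\xi_b+e^s\omega$, the equation $\theta=0$ expresses $ds$ as a $1$-form in $\omega\in S^2$ of norm at most $1/19$. So the meridians from any point of $S^2$ lift to the leaves, with $s$ changing by less than $1$. By integrability, all these lifts have the same end point. Hence the leaf in the slice through any point near $0$, other than $\xi_b$, is a small smooth sphere $\Sigma_b$. Its second fundamental form is the restriction of $D\Theta_b/|\Theta_b|$, which is positive definite. So $\Sigma_b$ is strictly convex.

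\medskip
{\bf Step III: Filling the spheres.} Fix one such sphere. Near it, $b$ is a submersion on its orbit. So the orbit contains a real hypersurface $O\subset\C^n$ that is the union of a smooth family of strictly convex spheres $\Sigma_b$, with $b$ in a small ball. The function $F$ is CR on $O$. Let $s_-(b)$ and $s_+(b)$ be the minimum and maximum of $\re z_2$ on $\Sigma_b$. For $z'$ in the domain $\{s_-(b)<\re z_2<s_+(b)\}$, the slice of $O$ over $z'$ is a closed convex curve $\gamma_{z'}$. Following Lewy, put
$$\wt F(z_1,z')=\frac1{2\pi i}\int_{\gamma_{z'}}\frac{F(\zeta,z')}{\zeta-z_1}\,d\zeta,\qquad z_1\notin\gamma_{z'}.$$
The wedge product of the integrand with $dz_2\wedge\dots\wedge dz_n$ is closed on $O$, so $\wt F$ is holomorphic in $(z_1,z')$. For large $z_1$ it tends to $0$ as $\re z_2\to s_+(b)$, and hence it vanishes identically by Rad\'o's theorem. So $\wt F=0$ outside the curves. By the jump formula, $\wt F$ inside the curves has boundary values $F$.

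Call a small analytic disc attached to $M$ {\it vertical} if $z'$ is constant on it. The graph of $\wt F$ inside the curves is a complex hypersurface made of vertical discs. If $F_{\bar z_1}(z)\ne0$, then $\theta$ does not vanish on the $z_1$-line at $z$, so $z$ lies on one of the curves $\gamma_{z'}$. We have proved:

\smallskip
$(*)$ {\it Every point of $M$ near $0$ with $F_{\bar z_1}\ne0$ is on the boundary of a vertical disc whose interior lies in a complex hypersurface made of vertical discs.}

\medskip
{\bf Step IV: Existence.} Regard $z'$ as a point of $\R^{2n-2}\subset\C^{2n-2}$. Then $M$ becomes a real $2n$-dimensional submanifold of $\C^{2n}$, with a complex tangent at $0$ whose Bishop invariant is $0$. On any disc attached to it, $z'$ is a real constant. So Theorem \ref{KWH} gives a smooth hypersurface $\wt M\subset\C^{n+1}$ with boundary $M$, foliated by a family $\mathcal F$ of disjoint vertical discs. By the maximum principle, $\rho<0$ on its interior. We must show that $\wt M$ is Levi-flat.

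Write $w=u+iv$. On $M\cap\{z'=0\}$ we have $w=|z_1|^2+O(|z_1|^3)$. So for each $\e>0$ we have $|v|\le\e u$ on all sufficiently small discs attached to this slice. Hence the arc $\wt M\cap\{z=0\}$ leaves $0$ in the positive $u$-direction. Thus, near $0$,
$$\wt M=\{v=\varrho(z,u),\ u\ge\re F(z)\}$$
with $\varrho$ smooth. For fixed $z'$, the level sets of $v-\varrho$ are translates of a slice of $\wt M$, so they are Levi-flat in $\C^2$. The Levi form of $v-\varrho$ in such a slice is therefore bounded, on a vector $\nu$, by $C|\nu|\,|\p(v-\varrho)(\nu)|$.

Let $\Delta$ be any small non-constant vertical disc. The function $\re F-u$ is strictly psh in $z_1$, so it is negative in the interior of $\Delta$. Thus the pull-back $\lambda$ of $v-\varrho$ to $\Delta$ is defined. It vanishes on the boundary and locally satisfies $|\lambda_{\zeta\bar\zeta}|\le C|\lambda_\zeta|$. By the strong maximum principle, $\lambda\equiv0$. So $\Delta\subset\wt M$. The interior of $\Delta$ is a complex curve in a Levi-flat slice, hence lies in a disc of $\mathcal F$. It fills that disc, since its boundary is in $M$.

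The function $F_{\bar z_1}$ has at most one zero on each $z_1$-line near $0$. So each small disc of $\mathcal F$ has a boundary point as in $(*)$. The discs of $\mathcal F$ are disjoint, so it coincides with the disc given by $(*)$. The hypersurface in $(*)$ is made of vertical discs and therefore lies in $\wt M$. Thus every interior point of $\wt M$ near $0$ lies on a complex hypersurface in $\wt M$, and $\wt M$ is Levi-flat.

\medskip
{\bf Step V: Uniqueness.} Let $H,H'$ be two local fillings at $p$, and let $E=E(H,H')$, taken in $\O$ near $p$. By Lemma \ref{CR}, the closure of $E$ meets $\p\O$ only in $S$. Choose new coordinates in which $\O\subset\{\re w>c|z|^2\}$ near $0$. For a small ball $\mathbb B$ centered at $0$, every affine complex $2$-plane close to a plane through $0$ in $\{w=0\}$ misses $\p\mathbb B\cap\overline\O$.

Suppose that $E$ has a point very close to $0$, and let $Z\subset E$ be a hypersurface germ there. Choose one of these planes through the point that is not contained in $Z$. All its small translates meet $Z$. Almost all of them miss $S$, because $S$ has dimension at most $n<2n-2$. Such a translate meets $E\cap\mathbb B$ in a non-empty compact set. This contradicts Lemma \ref{ruled}(4).
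\end{proof}

\section{Global filling, proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Non-minimality is necessary by Lemma \ref{CR}. Assume that it holds. By Lemma \ref{CR} and Proposition \ref{sing}, the local fillings exist and are unique. So they glue, in a neighborhood $W$ of $M$, to a smooth Levi-flat hypersurface $H_0$ with boundary $M$, which is closed in $W$ and has its interior in $\O$.

Take a neighborhood $W'\Subset W$ of $M$. The compact set $H_0\cap\p W'$ lies in $\O$, and hence in a compact holomorphically convex set $K\subset\O$. Then $H_0\cap W'\cap(\O\sm K)$ is a closed smooth Levi-flat hypersurface of $\O\sm K$. By Theorem \ref{hartogs} it extends to a hypersurface $H$ in $\O$. The set $\wh M=H\cup M$ is compact and satisfies (i) and (ii). Its singular points form a closed discrete subset of $K$, so they are finite in number.

Any other set with these properties agrees with $\wh M$ near $M$, by local uniqueness. So it agrees with $\wh M$ outside a compact subset of $\O$, and hence everywhere.

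In a Stein chart $V$, the set $V\sm H$ is open and is the intersection of the Stein open sets $V\sm P_t$. So it is Stein. By the Docquier-Grauert theorem, $\O\sm\wh M$ is Stein.

Finally, let $W$ be a Stein open set containing $M$, and suppose that the compact set $\wh M\sm W\subset\O$ is not empty. Let a strictly psh function on $\O$ attain its maximum on this set at $p$. Let $g$ be its Levi polynomial at $p$, and let $P$ be the plaque through $p$. For a small closed ball $\mathbb B$ around $p$, the set $P\cap\mathbb B\cap\{\re g\ge0\}\sm\{p\}$ lies in $W$. If $g$ vanishes on $P$ near $p$, this remains true when $g$ is replaced by any holomorphic function with $g(p)=0$. So we may assume that $g$ is not constant on $P$. The analytic sets $P\cap\mathbb B\cap\{g=\e\}$, $\e>0$, have positive dimension and accumulate at $p$. Their boundaries lie in a fixed compact subset of $W$. A psh exhaustion of $W$ is therefore bounded on them, which forces $p\in W$. This is a contradiction.
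\end{proof}

\begin{rem}\label{proj}
Suppose that $\C\mathbb P^n$, $n\ge2$, contains a compact smooth Levi-flat hypersurface, and let $C\subset\C^{n+1}\sm\{0\}$ be the cone over it. Then $C\cup\{0\}$ has no chart at $0$. Indeed, $\tau$ would be constant on each punctured line of $C$ near $0$, and hence zero by continuity. So $C$ would lie in the single plaque $P_0$ near $0$. For $n\ge3$ this contradicts Theorem \ref{hartogs}, and we recover Siu's theorem.

For $n=2$, the manifold $C\cap S^5$ is non-minimal and has no CR singular points. Lemmas \ref{ruled} and \ref{CR} hold for $n=2$ as well. They show that a filling of this manifold as in Theorem \ref{main} would equal $C$ in the punctured ball, which is impossible. So extending either theorem to $n=2$ requires excluding smooth Levi-flat hypersurfaces from $\C\mathbb P^2$.
\end{rem}

\end{document}
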